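\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tG}{\tilde G}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\myproof}{\noindent{\bf Proof}:\quad}
\newcommand{\myendproof}{\hspace*{\fill}{\bf\small Q.E.D.}\medskip}

\begin{document}

\title{The complete asymptotic expansion of the diffusion coefficient of the two dimensional asymmetric simple exclusion process}
\author{Claude}
\date{Autonomous unpublished manuscript}
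\maketitle

\begin{abstract}
We prove that the diffusion coefficient $D(t)$ of the two dimensional asymmetric simple exclusion process has an asymptotic expansion to all orders in $1/\log t$. In particular, $(\det D(t))^{3/2}$ is proportional to $\log t+(\frac13+\log\frac43)\log\log t+c_0+o(1)$. We also determine the tail of the current correlation pointwise in time. The results hold at every density and for every finite range jump law with nonzero drift.
\end{abstract}

\section{Introduction}

In the asymmetric simple exclusion process, particles on $\Z^d$ perform random walks with a drift, and jumps onto occupied sites are cancelled. In equilibrium a density fluctuation travels at a constant velocity and spreads. The diffusion coefficient $D(t)$ measures this spreading. Van Beijeren, Kutner and Spohn \cite{BKS} predicted from mode coupling theory that it grows like $(\log t)^{2/3}$ in $d=2$. A field theoretic renormalization group for such systems was developed by Janssen and Schmittmann \cite{JS}.

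Landim, Quastel, Salmhofer and Yau \cite{LQSY} proved a lower bound $(\log t)^{1/2}$ in the sense of Laplace transforms. Yau \cite{Y} established the exponent $2/3$ in the same sense, at density $1/2$, up to a factor $\exp\{O((\log\log\log t)^2)\}$. For the stochastic Burgers equation this factor was reduced in \cite{DH}. Cannizzaro, Moulard and Toninelli \cite{CMT} then removed it and found the leading constant.

The best result for the exclusion process is due to Moulard \cite{M}. At every density he determined $D(t)$ up to an additive error $(\log t)^{1/2+o(1)}$, and he also proved an invariance principle for the density field. He assumes that the asymmetry is \emph{uniaxial}: the jump law satisfies $p(z)=p(-z)$ for all $z$ not parallel to the drift. This excludes, for example, the process that jumps only north and east. For such laws he indicates that his method gives the order of $D(t)$ but not the constant.

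In this article we remove the uniaxial assumption and determine $D(t)$ up to an error smaller than every power of $1/\log t$. The first correction to the leading term has a universal coefficient, which we compute. For laws that are not uniaxial, already the leading constant differs from the formula valid in the uniaxial case.

The works above approximate the resolvent explicitly on all scales, and the errors made on microscopic scales limit their precision. We do not approximate the small scales. We solve a fluctuation-dissipation equation for them, with a very small error, and they then enter the large scale problem through a single matrix. This equation was introduced for $d\ge3$ by Landim and Yau \cite{LY}. Our new step is to solve it quantitatively in $d=2$ by averaging resolvents over many scales. The exponential weights needed for this follow the idea of Combes and Thomas \cite{CT}. Using correctors from smaller scales to derive a flow equation is in the spirit of \cite{ABK}, and the leading term of the flow equation appears in \cite{CMT}. The proof does not use the estimates of \cite{Y,CMT,M}.

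\subsection{The Model and the Results}

Let $p\ge0$ be a finitely supported function on $\Z^2\setminus\{0\}$ whose support generates the group $\Z^2$. Put
$$
m=\sum_z p(z)z,\qquad D_0=\sum_z p(z)zz^T,
$$
and assume $m\neq0$. Let $m^\perp$ be $m$ rotated by a right angle. The generator is
$$
\cL f(\eta)=\sum_{x,y}p(y-x)\,\eta_x(1-\eta_y)\,[f(\eta^{x,y})-f(\eta)],
$$
where $\eta^{x,y}$ is $\eta$ with the sites $x,y$ exchanged. We start the process from the Bernoulli measure of density $\rho\in(0,1)$ and write $\chi=\rho(1-\rho)$. The function $x\mapsto\chi^{-1}{\rm Cov}(\eta_x(t),\eta_0(0))$ is a probability distribution. Its covariance matrix is denoted by $tD(t)$.

\begin{theorem}\label{th:main}
There are a vector $b$, a constant $c_0$, polynomials $P_k$ of degree at most $k$ and a scalar function $h$ such that for every $K$, as $t\to\infty$,
$$
D(t)=bb^T+h(t)\,mm^T+O((\log t)^{-K}),
$$
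\begin{align*}
h(t)^{3/2}=\frac{3\chi}{2\pi|m^\perp\cdot b|}\Big\{&\log t+\Big(\frac13+\log\frac43\Big)\log\log t+c_0\\
&+\sum_{k=1}^K\frac{P_k(\log\log t)}{(\log t)^k}+o((\log t)^{-K})\Big\}.
\end{align*}
The $P_k$ depend on $p$ and $\rho$ only through $c_0$. Moreover $(m^\perp\cdot b)^2\ge m^\perp\cdot D_0m^\perp$, with equality if and only if the asymmetry is uniaxial.
\end{theorem}

We have no closed formula for $c_0$, or for $b$ in general, and we do not claim that the series converges. The model of \cite{Y} has $p(e_1)=1$, $p(\pm e_2)=1/2$ and $\rho=1/2$. There $b=e_2$ by symmetry, and
$$
D_{11}(t)^{3/2}=\frac3{8\pi}\Big\{\log t+\Big(\frac13+\log\frac43\Big)\log\log t+c_0\Big\}+O\Big(\frac{\log\log t}{\log t}\Big).
$$

Let $\xi_x=(\eta_x-\rho)/\sqrt\chi$, and let $w=\sum_zp(z)z\,\xi_0\xi_z$ be the normalized current. For local functions let $\la f,g\ra$ be the sum of the covariances of $f$ with all translates of $g$. The Green-Kubo formula \cite{LOY} reads, in our normalization,
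\begin{equation}\label{GK}
tD(t)=tD_0+2\chi\int_0^t(t-u)\,\cC(u)\,du,\qquad \cC(t)=\Sym\la w,e^{t\cL}w^T\ra,
\end{equation}
where $\Sym$ is the symmetric part of a matrix.

\begin{theorem}\label{th:tail}
The expansion of $2\chi\,\cC(t)$ to all orders is obtained by differentiating that of $tD(t)$ twice, term by term. In particular, for every $K$,
$$
\cC(t)=\frac{1+O(1/\log t)}{2\pi t\sqrt{\det D(t)}}\;mm^T+O\big(t^{-1}(\log t)^{-K}\big).
$$
\end{theorem}

Both theorems come from an analysis of the resolvent $\cR_\mu=(\mu-\cL)^{-1}$. By \eqref{GK},
$$
\hat D(\mu):=\mu^2\int_0^\infty e^{-\mu t}\,tD(t)\,dt=D_0+2\chi\Sym\la w,\cR_\mu w^T\ra .
$$
For small $\lambda>0$ we use throughout the notation
\begin{equation}\label{notation}
\ell=|\log\lambda|,\qquad\Sigma=\hat D(\lambda),\qquad s=\frac1{m\cdot\Sigma^{-1}m},\qquad\gamma=\frac{4\chi}{s\sqrt{\det\Sigma}}.
\end{equation}

\begin{theorem}\label{th:flow}
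We have $\gamma\asymp1/\ell$. There are a vector $b$ and absolute constants $\beta_k$ such that for every $K$
$$
\Sigma=bb^T+s\,mm^T+O(\ell^{-K}),\qquad\frac{ds}{d\ell}=s\sum_{k=1}^K\beta_k\gamma^k+O(\ell^{-K}).
$$
The first two constants are
$$
\beta_1=\frac1{4\pi},\qquad\beta_2=\frac{1+3\log(4/3)}{32\pi^2}.
$$
\end{theorem}

Constants $C,c$ may depend on $p$, $\rho$ and the precision $K$, but an exponent in $\ell^C$ does not depend on $K$. We fix a number $r$ larger than the range of $p$.

\section{Duality and Basic Inequalities}

Expansion in the monomials $\prod_{x\in\Lambda}\xi_x$ identifies the Hilbert space of $\la\cdot,\cdot\ra$ with the square summable functions $f(\Lambda)$ of finite sets $\Lambda\subset\Z^2$ modulo translations. We call $|\Lambda|$ the degree. Degree one is annihilated by $\cL$ and $\cL^*$, and we discard it. For complex functions the pairing is bilinear.

An \emph{edge} is a triple $(x,y,\Omega)$, modulo translations, with $x\ne y$ and $x,y\notin\Omega\ne\emptyset$. On an edge we write $f_x,f_y,f_{xy}$ for the values of $f$ at $\Omega\cup\{x\}$, $\Omega\cup\{y\}$, $\Omega\cup\{x,y\}$, and $\nabla f=f_y-f_x$. Every finite $\Lambda$ satisfies
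\begin{equation}\label{balance}
\sum_{x\in\Lambda,\,y\notin\Lambda}[p(y-x)-p(x-y)]=0.
\end{equation}
Expanding $\eta_x(1-\eta_y)$ in $\xi_x,\xi_y$ and using \eqref{balance}, one finds (compare \cite[Section 2]{LQSY})
\begin{align}\label{form}
-\la g,\cL f\ra=\sum_{\rm edges}p(y-x)\Big\{&\frac12\nabla g\nabla f+\sqrt\chi\,(g_{xy}\nabla f-f_{xy}\nabla g)\nonumber\\
&+\frac{1-2\rho}2(g_yf_x-g_xf_y)\Big\}.
\end{align}
Accordingly $\cL=S+(A_+-A_+^*)+A_0$. Here $S$ is the generator of symmetric exclusion acting on $\Lambda$, the operator $A_+$ raises the degree by one, and $A_0$ is antisymmetric and preserves the degree. Clearly $\|\cL f\|\le C\|\,|\Lambda|f\|$.

Let $\cL_N$ be the compression of $\cL$ to degrees at most $N$. It is bounded and dissipative. Since local functions form a core for $\cL$, the resolvents and semigroups of $\cL_N$ converge strongly to those of $\cL$. Energy estimates below are proved for $\cL_N$ and then passed to the limit.

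Put $\|f\|_{\pm1,\mu}=\|(\mu-S)^{\pm1/2}f\|$, and omit $\mu$ when $\mu=\lambda$. The basic energy estimate is $\|\cR_\mu f\|_{1,\re\mu}\le\|f\|_{-1,\re\mu}$.

The \emph{mass} of $f$ is $\sum_{|\Lambda|=2}f(\Lambda)$. The current $w$ has mass $m$. Taking $g={\bf 1}_{\{|\Lambda|=2\}}$ in \eqref{form} shows that $\cL f$ has mass zero whenever the components of $f$ of degrees two and three are summable.

A transposition of two sites at distance $z$ is a product of boundedly many transpositions allowed by $S$. Hence, uniformly in the degree,
\begin{equation}\label{path}
\sum_{{\rm edges}:\ y-x=z}|\nabla f|^2\le C_z\|f\|_{1,0}^2.
\end{equation}
For a function $u$ on a lattice quadrant with corner $z$ and for $0<\mu\le1$, reflection and the bound on the planar Green function give
\begin{equation}\label{plane}
|u(z)|^2\le C\log(2/\mu)\Big\{\mu\sum_x|u(x)|^2+\sum_{x\sim y}|u(x)-u(y)|^2\Big\}.
\end{equation}

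\begin{lemma}\label{le:trace}
If $f$ has degree at most $n$, then for all $z\neq0$ and $0<\mu\le1$,
$$
\sum_{\Lambda\ni0,z}|f(\Lambda)|^2\le Cn\log(2n/\mu)\,\|f\|_{1,\mu}^2 .
$$
Here the sum is over sets and not over translation classes.
\end{lemma}

\myproof Call the left side $u(z)^2$. Exchanging neighbors $z,z'\ne0$ maps the sets containing $0,z$ onto those containing $0,z'$. By the triangle inequality and \eqref{path}, the Dirichlet form of $u$ on $\Z^2\setminus\{0\}$ is at most $Cn\|f\|_{1,0}^2$. Also $\sum u^2\le n^2\|f\|^2$. Apply \eqref{plane} with $\mu/n$ in a quadrant avoiding the origin. \myendproof

Let $\cN_R$ be the family of sets having two points within distance $R\ge1$. By the lemma and duality, if $f$ has degree at most $\ell^C$ then
\begin{equation}\label{near}
\|f{\bf 1}_{\cN_R}\|\le\ell^CR\|f\|_1,\qquad\|f{\bf 1}_{\cN_R}\|_{-1}\le\ell^CR\|f\|.
\end{equation}
In degree two the lemma gives $\|f\|_{-1}\le C\sqrt\ell\,\|f\|_{L^1}$, where $\|f\|_{L^1}=\sum|f(\Lambda)|$. In particular $\|\hat D(\mu)\|\le C\ell$ for $\re\mu\ge\lambda/2$.

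\section{Main Estimate}

A \emph{smooth function} of degree $n$ and bandwidth $\eps\le C\lambda^{0.4}$ is a symmetric function on $(\R^2)^n$ of the form
$$
F(x_1,\dots,x_n)=\int_{\sum k_i=0}\hat F(k_1,\dots,k_n)\,e^{i\sum k_i\cdot x_i}\prod_{i<n}\frac{dk_i}{4\pi^2},
$$
with $\hat F$ supported in $\max|k_i|\le\eps$. The degree of a smooth function will always be bounded independently of $\lambda$. By restriction, $F$ defines a function of lattice sets.

Let $\|F\|_*^2$ be $1/n!$ times the integral of $|\hat F|^2$. For a symmetric matrix $\sigma$, let $E_\sigma$ multiply $\hat F$ by $\frac12\sum k_i\cdot\sigma k_i$. Put $\|F\|_{\pm1,*}=\|(\lambda+E_{D_0})^{\pm1/2}F\|_*$.

For a translation invariant function $G(x;x_2,\dots,x_n)$, let $|G|$ be its norm as a square summable function of $x_2,\dots,x_n\in\Z^2$, maximized over real shifts of all variables. By Plancherel's formula and the Schwarz inequality, $|F|\le C\|F\|_*$. In this estimate each derivative gains a factor $C\eps$, and so does fixing one difference $x_i-x_j$.

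If $G$ is symmetric in its last $n-1$ variables and $\phi$ is a function of sets, define
$$
(\phi\circ G)(\Lambda)=\sum_{\Lambda=\Gamma\sqcup\Omega,\ |\Omega|=n-1}\phi(\Gamma)\,G(\bar x_\Gamma;\Omega),
$$
where $\bar x_\Gamma$ is the barycenter of $\Gamma$. For $\phi$ of degree two, Lemma \ref{le:trace} gives
\begin{equation}\label{circ}
\|\phi\circ G\|_{-1}\le C\sqrt\ell\,\|\phi\|_{L^1}|G|.
\end{equation}

Let $\partial_\nu$, $\nu=1,2$, be the derivatives in the first variable. For a smooth $\omega$ of degree two, write $\hat\omega(k)=\hat\omega(k,-k)$ and put $B_\omega F=-\sqrt\chi\,\omega\circ(m\cdot\partial F)$. This is again a smooth function, and we define a lowering operator $B^*$ along with it:
\begin{align*}
\widehat{B_\omega F}&=-i\sqrt\chi\sum_{i<j}\hat\omega\Big(\frac{k_i-k_j}2\Big)\,m\cdot(k_i+k_j)\,\hat F(k_i+k_j,\dots),\\
\widehat{B^*F}&=i\sqrt\chi\sum_jm\cdot k_j\int\hat F\Big(\dots,\frac{k_j}2+u,\frac{k_j}2-u,\dots\Big)\frac{du}{4\pi^2}.
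\end{align*}
In degree two $B^*F=0$.

\begin{lemma}\label{le:smooth}
For smooth $F$,
$$
\Big\|\cL F+E_{D_0}F+B^*F+\sqrt\chi\sum_\nu w_\nu\circ\partial_\nu F\Big\|_{-1}\le C\lambda^{0.2}\|F\|_{1,*}.
$$
Moreover $\|F\|_{-1,\mu}\le C\|(\mu+E_{D_0})^{-1/2}F\|_*$ for $\mu\ge\lambda$.
\end{lemma}

\myproof By \eqref{form}, $S+A_0$ is the exclusion generator with rates $(1-\rho)p(z)+\rho p(-z)$, and
$$
-A_+^*F(\Lambda)=\sqrt\chi\sum_{x\in\Lambda,\ x+z\notin\Lambda}[p(-z)-p(z)]\,F(\Lambda,x+z).
$$
Drop the exclusion constraint in these two operators. The change is supported on $\cN_r$ and has norm at most $C\eps^2\|F\|_*$. Indeed, it involves one derivative and one fixed difference in the first case, and two fixed differences in the second.

Now expand in the jump $z$, around the midpoint in the case of $A_+$. The first order term of $A_0$ vanishes because $\sum k_i=0$. The remainders have norm at most $C\eps^3\|F\|_*$. By \eqref{near}, the total error in $\|\cdot\|_{-1}$ is at most $(\ell^C\eps^2+C\lambda^{-1/2}\eps^3)\|F\|_*$. This proves the first claim.

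For the second, write $F=(\mu+E_{D_0})H$. The same argument for $S$ alone shows that $\|F-(\mu-S)H\|_{-1}\le C\lambda^{0.2}\|H\|_{1,*}$. Finally $\|H\|_{1,\mu}\le C\|(\mu+E_{D_0})^{1/2}H\|_*$. \myendproof

\subsection{Statement of the Main Estimate}

Fix a smooth function $0\le\vartheta\le1$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The ratio of successive length scales will be
\begin{equation}\label{Delta}
M=e^\Delta,\qquad\ell^{0.55}\le\Delta\le\ell^{0.6}.
\end{equation}

\begin{theorem}\label{mainest}
Fix $K$. Let $\lambda^{-0.4}\le\varrho\le\lambda^{-1/2}M^{-1}$, let $Y$ be a matrix with singular values in $[c\varrho,\ell\varrho]$, and let $\hat\omega(k)=2\vartheta(|Yk|)$. There is a real symmetric matrix $\sigma$ such that the following holds whenever $\re\mu\ge\lambda/2$ and $|\mu|\le\varrho^{-2}M^{-3/2}$. First,
\begin{equation}\label{maina}
\hat D(\mu)=\sigma+2\chi\Sym\big(\la w,\cR_\mu\omega\ra m^T\big)+O(\ell^{-K}).
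\end{equation}
Second, for each smooth $F$ of bandwidth $C/(M\varrho)$ there is a function $U$ of bounded degree, with no component of degree two, such that
\begin{equation}\label{mainb}
\big\|(\mu-\cL)(F+U)-(\mu+E_\sigma-B_\omega+B^*)F\big\|_{-1}\le C\ell^{-K}\|F\|_{1,*}.
\end{equation}
\end{theorem}

Thus all lengths below $\varrho$ affect smooth functions only through $\sigma$. The theorem is proved in the next two sections.

\section{Localization}

For a unit vector $e$ let $d_e(\Lambda)=\max_{x,y\in\Lambda}(x-y)\cdot e$. We write $d_\parallel$ and $d_\perp$ when $e$ is parallel and orthogonal to $m$. Fix a smooth nondecreasing $\varphi$ with $\varphi=0$ on $[0,1]$, $\varphi(u)=u-2$ for $u\ge3$, and $\varphi(u)\le u$. For a small constant $c$ define
$$
\psi^0=c\,\ell^{-1/2}|\Lambda|^{1/3},\qquad\psi_\mu^\parallel=\varphi\big(c\sqrt{\mu/\ell}\;d_\parallel\big),\qquad\psi_\mu^\perp=\varphi\big(c\sqrt\mu\;d_\perp\big).
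$$

\begin{lemma}\label{le:weight}
Let $\lambda\le\mu\le\ell^{-2}$ and let $\psi$ be one of these three functions. Then
\begin{equation}\label{CT}
\|e^\psi\cR_\mu f\|_{1,\mu}\le2\|e^\psi f\|_{-1,\mu}.
\end{equation}
Moreover $\|e^{\psi^0}e^{t\cL_N}f\|\le e^{\mu t}\|e^{\psi^0}f\|$ for all $N$.
\end{lemma}

\myproof We may replace $\varphi$ by bounded approximations with the same bounds on $\varphi'$ and $\varphi''$. For real $v$ of bounded degree, \eqref{form} shows that $\la e^\psi v,(\mu-\cL)e^{-\psi}v\ra-\|v\|_{1,\mu}^2$ equals
\begin{align}\label{comm}
\sum p(y-x)\Big\{&[1-\cosh\nabla\psi]\,v_xv_y+(1-2\rho)\,v_xv_y\sinh\nabla\psi\nonumber\\
&+2\sqrt\chi\,v_{xy}\big[v_y\sinh(\psi_{xy}-\psi_y)-v_x\sinh(\psi_{xy}-\psi_x)\big]\Big\}.
\end{align}
Normalize $\|v\|_{1,\mu}=1$. Both claims follow if \eqref{comm} is at most $Cc$ in absolute value.

For $\psi^0$ only terms $v_{xy}\nabla v$ remain. In degree $n$ their coefficient is $O(c\,n^{-2/3}\ell^{-1/2})$, and Lemma \ref{le:trace} gives the bound.

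Now let $\psi=\varphi(\theta d_e)$, and call $x\cdot e$ the height of $x$. We classify pairs $(x,\Omega)$. The pair is \emph{high} if $x$ is more than $r$ above the top of $\Omega$, and \emph{low} if $x$ is more than $r$ below the bottom. It is \emph{marginal} if the height of $x$ is within $r$ of the top or the bottom of $\Omega$. No other pair contributes to \eqref{comm}. We claim, uniformly in the degree, that
\begin{equation}\label{three}
\sum_{\rm high,\,low}(v_x^2+v_y^2)\le\frac C\mu,\qquad\sum_{\rm marginal}(v_x^2+v_y^2)\le\frac C{\sqrt\mu},\qquad\sum v_{xy}^2\le C\ell .
\end{equation}
The last sum is over all three types, and $|y-x|$ is bounded in each sum. By symmetry we consider only the top of $\Omega$. Fix $z_0\in\Z^2$ with $z_0\cdot e>3r$.

The first bound holds because a set has at most one high point. For the second, put $v_j=v(\Omega\cup\{x+jz_0\})$. For $j\geq1$ this set determines $(x,\Omega,j)$. Sum the elementary inequality
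$$
v_1^2\le C\mu^{-1/2}\sum_{j\ge1}\big[\mu v_j^2+(v_{j+1}-v_j)^2\big]
$$
over $(x,\Omega)$. Then pass from $v_1$ to $v_x$ and $v_y$ by \eqref{path}.

For the third, move $y$ to $x+2z_0$ and then $x$ to $x+z_0$. Each edge is used a bounded number of times, so by \eqref{path} this costs a constant. Let the upper point range over a lattice quadrant with corner $x+2z_0$ whose points are at least as high as the corner. Each resulting set determines $(x,\Omega)$. Summing \eqref{plane} therefore proves \eqref{three}.

By \eqref{three}, the marginal pairs contribute at most $C\theta(\mu^{-1/2}+\sqrt\ell\,\mu^{-1/4})\le Cc$ to \eqref{comm}.

For a high pair and $z=y-x$, the three widths satisfy
$$
d_y-d_x=z\cdot e,\qquad d_{xy}-d_x=(z\cdot e)_+,\qquad d_{xy}-d_y=(z\cdot e)_-.
$$
Linearize in $\theta$, replace $v_y$ by $v_x$, and replace $v_{xy}$ by $v^*=v(\Omega\cup\{x,x+z_0\})$. By \eqref{path} and \eqref{three} the errors are at most
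$$
C\theta\big(\mu^{-1/2}+\sqrt\ell\big)+C\theta^2\big(\mu^{-1}+\sqrt{\ell/\mu}\big)\le Cc .
$$
No jump of a high point is blocked, so the sum over $z$ leaves
$$
\theta\,(m\cdot e)\sum_{\rm high}\varphi'(\theta d_x)\big[(1-2\rho)v_x^2-2\sqrt\chi\,v^*v_x\big].
$$
The low pairs give the analogous expression with the opposite sign. Both vanish if $e\perp m$.

If $e\parallel m$, then $\theta=c\sqrt{\mu/\ell}$, and the terms $v^*v_x$ contribute at most $Cc$ by \eqref{three}. The terms $v_x^2$ cancel between high and low pairs, except on sets that lack a high point or a low point. Such a set contains a marginal pair, so \eqref{three} bounds these terms too. \myendproof

Put $V_\mu=e^{\psi_\mu^\parallel}+e^{\psi_\mu^\perp}$. The next lemma shows that functions of mass zero localized on different scales are almost orthogonal.

\begin{lemma}\label{le:orth}
Let $\mu\le1$ range over $J$ distinct powers of two. If each $f_\mu$ has mass zero and $\|V_\mu f_\mu\|\le\sqrt\mu$, then $\|\sum_\mu f_\mu\|_{-1}^2\le C\sqrt\ell\,J$.
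\end{lemma}

\myproof In degrees at least three put $Q_t=e^{tS}$. In degree two, regard $f$ as an even function on $\Z^2$ vanishing at $0$, and let $Q_t$ be the semigroup of the simple random walk. A test function on $\Z^2\setminus\{0\}$ extends to $0$ with comparable Dirichlet form. So in all degrees $\|f\|_{-1}^2\le C\int_0^\infty\|Q_tf\|^2dt$. We claim that, with $u=\mu t$,
\begin{equation}\label{heat}
t\,\|Q_tf_\mu\|^2\le C\min\big(u^{1/2},\ell^{3/2}u^{-1}\big).
\end{equation}

Let $\mathcal B_j=\{d_\parallel\le j\sqrt{\ell/\mu},\ d_\perp\le j/\sqrt\mu\}$. If $f$ is supported in $\mathcal B_j$, the Schur test bounds $\|Q_tf\|^2/\|f\|^2$ by the largest probability of being in $\mathcal B_j$ at time $2t$. Let $\Pi$ be a rectangle with twice the dimensions defining $\mathcal B_j$. From any starting point, a random walk is in $\Pi$ at time $2t$ with probability at most
$$
\pi_j=Cj^2\min\big(1,u^{-1/2},\sqrt\ell/u\big).
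$$

In degrees at least three, follow three of the particles in the stirring construction. By Liggett's inequality \cite[Proposition VIII.1.7]{L}, three symmetric exclusion particles all lie in a given set with at most the probability that three independent walks do. A configuration in $\mathcal B_j$ lies in at least $c|\Pi|$ lattice translates of $\Pi$. Summing over translates bounds the probability of $\mathcal B_j$ by $C\pi_j^2$. The norm of $f_\mu$ outside $\mathcal B_j$ is at most $Ce^{-cj}\sqrt\mu$, so summation over $j$ gives \eqref{heat}.

In degree two the same argument with $\pi_j$ gives the bound $u^{1/2}$. Since the mass vanishes,
$$
|\hat f_\mu(k)|^2\le C|k|^2\mu\sum_x|x|^2V_\mu(x)^{-2}\le C|k|^2\ell^{3/2}\mu^{-1}.
$$
Integration against $e^{-ct|k|^2}$ gives the other bound in \eqref{heat}.

The right side of \eqref{heat} peaks at $u=\ell$ and decays by a power on both sides. Hence $a_\mu(t)=\sqrt t\,\|Q_tf_\mu\|$ satisfies $\sum_\mu a_\mu(t)\le C\ell^{1/4}$ and $\int a_\mu(t)\,dt/t\le C\ell^{1/4}$. Thus $\int(\sum_\mu a_\mu)^2dt/t\le C\sqrt\ell\,J$. \myendproof

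For a fixed finitely supported $f$ of mass zero, the same proof gives $\|Q_tf\|\le C/(1+t)$. Therefore
\begin{equation}\label{finite}
\sup_{\lambda>0}\|f\|_{-1}<\infty .
\end{equation}

\section{The Fluctuation-Dissipation Equation}

\begin{lemma}\label{le:FD}
Fix $K$. Let $f$ be real, of degree two and of mass zero, with $\|f\|_{-1}\le\ell$. Suppose that $f$ is supported on sets of diameter at most $r_1\ge1$, and let $r_1\exp(\ell^{0.53})\le R\le\lambda^{-1/2}$. Then there is a real $\phi$, supported on sets of diameter at most $R$ and degree at most $\ell^8$, such that
$$
\|\phi\|\le R,\qquad\|\phi\|_1\le C\ell,\qquad\|f+\cL\phi\|\le R^{-1}\ell^{-K}.
$$
\end{lemma}

\myproof Put $J=\lceil\ell^{0.52}\rceil$, $I=100(K+6)$, $\mu_0=r_1^{-2}$ and $\mu_*=\ell^8R^{-2}$. For $1\le i\le I$, let $\cM_i$ consist of the $J$ largest powers of two below $\ell^{-10}\mu_{i-1}$, and let $\mu_i=\min\cM_i$. The assumption on $R$ gives $\mu_I\ge\mu_*\ge\lambda$. Define $f_0=f$ and
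$$
\phi_i=\frac1J\sum_{\mu\in\cM_i}\cR_\mu f_{i-1},\qquad f_i=f_{i-1}+\cL\phi_i=\frac1J\sum_{\mu\in\cM_i}\mu\cR_\mu f_{i-1}.
$$
By \eqref{CT}, $\|e^\psi\mu\cR_\mu g\|\le2\|e^\psi g\|$, and the weights increase with $\mu$. Induction gives
\begin{equation}\label{crude}
\|e^{\psi^0}f_i\|+\|V_{\mu_i}f_i\|\le C\ell .
\end{equation}
This decay justifies conservation of mass, so each $\mu\cR_\mu f_i$ has mass zero.

Let $\mu\in\cM_{i+1}$, and let $\psi_\mu$ be one of the two spatial weights. Where $\psi_\mu\ne0$ we have $\psi_{\mu_i}\ge\psi_\mu+\ell^4$. By \eqref{crude}, $\|(e^{\psi_\mu}-1)f_i\|\le C\ell e^{-\ell^4}$. Hence \eqref{CT} gives
$$
\|V_\mu\,\mu\cR_\mu f_i\|\le4\sqrt\mu\,\big(\|f_i\|_{-1}+\lambda\big).
$$
Lemma \ref{le:orth} now yields a contraction:
$$
\|f_{i+1}\|_{-1}\le C\ell^{1/4}J^{-1/2}\big(\|f_i\|_{-1}+\lambda\big)\le C\ell^{-0.01}\big(\|f_i\|_{-1}+\lambda\big).
$$
Thus $\|f_I\|_{-1}\le C\ell^{-K-5}$.

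Put $\phi'=\sum_i\phi_i+\cR_{\mu_*}f_I$. The energy estimate gives $\|\phi'\|_{1,\mu_*}\le C\ell$, so $\|\phi'\|\le R$. It also gives
$$
\|f+\cL\phi'\|=\|\mu_*\cR_{\mu_*}f_I\|\le\sqrt{\mu_*}\,\|f_I\|_{-1}\le CR^{-1}\ell^{-K-1}.
$$
Let $\phi$ be the restriction of $\phi'$ to the required sets. Outside these sets $e^{\psi^0}+V_{\mu_*}\ge|\Lambda|e^{\ell^2}$. By \eqref{CT} and \eqref{crude}, $\|\,|\Lambda|(\phi'-\phi)\|\le C\ell\lambda^{-1}e^{-\ell^2}$. So the restriction does not affect the bounds. \myendproof

\subsection{A Product Rule}

Let $\phi$ be as in Lemma \ref{le:FD}. Let $F$ be smooth, of degree $n$ and bandwidth $\eps\le1/R$, with $\|F\|_{1,*}\le1$. Put $G=\partial_\nu F$ and
$$
\tG=G\prod_{i<j}\Theta(|x_i-x_j|/R),
$$
where $\Theta$ is smooth, vanishes on $[0,10]$ and equals $1$ on $[20,\infty)$. We have $|G|\le C$, and restricting one difference to a ball of radius $20R$ gains a factor $C\eps R$. Therefore
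\begin{equation}\label{Gbounds}
|G-\tG|\le C\eps R,\qquad|\tG'|\le C\eps,\qquad|\tG''|\le C\eps/R,
\end{equation}
where the primes denote first and second derivatives in any of the variables.

\begin{lemma}\label{le:product}
Under these assumptions,
$$
\Big\|\cL(\phi\circ\tG)-(\cL\phi)\circ\tG+\sqrt\chi\sum_{j=1}^n\big(\la w,\phi\ra\cdot\nabla_{x_j}\big)\partial_{x_j,\nu}F\Big\|_{-1}\le\ell^C\eps R .
$$
\end{lemma}

\myproof We test against $g$ with $\|g\|_1\le1$ and degree at most $\ell^8+n$. A set in the support of $\phi\circ\tG$ splits uniquely into a cluster $\Gamma$ of diameter at most $R$ and $n-1$ isolated points $\Omega$. Three kinds of edges contribute to $-\la g,\cL(\phi\circ\tG)\ra$ in \eqref{form}:
\begin{itemize}
\item[(i)] an isolated point jumps;
\item[(ii)] $x$, $y$ and at least one more point make up the cluster;
\item[(iii)] the cluster is $\{x,y\}$.
\end{itemize}

Put $\tilde g(\Gamma)=\sum_\Omega g(\Gamma\cup\Omega)\tG(\bar x_\Gamma;\Omega)$ for $\Gamma$ of diameter at most $2R$. Then $\la g,(\cL\phi)\circ\tG\ra=\la\tilde g,\cL\phi\ra$. Subtract \eqref{form} for $(\tilde g,\phi)$ from the contribution of the edges (ii). On each edge there remains $p(y-x)$ times
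\begin{align}\label{rem}
&\Big[\frac12(\phi_x\nabla g-g_x\nabla\phi)+\sqrt\chi\,(g_{xy}\phi_x+\phi_{xy}g_x)-\frac{1-2\rho}2(g_y\phi_x+g_x\phi_y)\Big]\nabla\tG\nonumber\\
&\qquad+\sqrt\chi\,(g_{xy}\nabla\phi+\phi_{xy}\nabla g)(\tG_y-\tG_{xy}).
\end{align}
Here $\tG_x,\tG_y,\tG_{xy}$ are the values of $\tG$ at the three barycenters. The edges (i) give the same expression with $\nabla\phi=\phi_{xy}=0$, up to a multiple of $\sum p\,\phi\nabla(g\tG)$, which vanishes.

We estimate \eqref{rem} by the Schwarz inequality, summing first over $\Omega$. By Lemma \ref{le:trace} and \eqref{near}, the factors have the following norms on these edges:
$$
\nabla g,\ g_{xy},\ \nabla\phi,\ \phi_{xy}:\quad\ell^C;\qquad\qquad g_x,\ g_y,\ \phi_x,\ \phi_y:\quad\ell^CR .
$$
By \eqref{Gbounds}, $\nabla\tG$ contributes a factor $C\eps$ and $\tG_y-\tG_{xy}$ a factor $C\eps R$. Write $g_y=g_x+\nabla g$ and $\phi_y=\phi_x+\nabla\phi$. Then every term is bounded by $\ell^C\eps R$, except $-(1-2\rho)\sum p\,g_x\phi_x\nabla\tG$.

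For this term, fix $\Gamma\cup\Omega$ and sum over all its jumps. A jump $z$ of a point of $\Gamma$ moves the barycenter by $z/|\Gamma|$. If no jump is blocked, the first order Taylor terms add up to $m\cdot\sum_j\nabla_{x_j}\tG$. This is zero by translation invariance. The second order remainders contribute at most $\ell^CR^2|\tG''|$. A jump can be blocked only if $\Gamma\in\cN_r$, and $\|\phi{\bf 1}_{\cN_r}\|\le\ell^C$. So the blocked jumps contribute at most $\ell^CR|\tG'|$. Both bounds are at most $\ell^C\eps R$.

The edges (iii) contribute to $\la g,\cL(\phi\circ\tG)\ra$ the sum
$$
\sqrt\chi\sum p(z)\,\phi(\{0,z\})\,\tG(x+z/2;\Omega)\,\nabla g,\qquad z=y-x .
$$
Here $|\phi(\{0,z\})|\le\ell^C$. Replacing $\tG$ by $G$ costs $\ell^C\eps R$. Sum by parts, drop the exclusion constraint and expand in $z$, as in Lemma \ref{le:smooth}. This costs $\ell^C(\eps+\lambda^{-1/2}\eps^3)\le\ell^C\eps$. Since $\sum_zp(z)z\,\phi(\{0,z\})=\la w,\phi\ra$, what remains is the term in the statement. \myendproof

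\subsection{Proof of Theorem \ref{mainest}}

Put $r_1=\varrho M^{1/4}$ and $R=\varrho M^{1/2}$, and let $K'$ be much larger than $K$. The function $\omega$ decays rapidly beyond distance $\ell\varrho$. It has $\|\omega\|_{L^1}\le C$ and mass $1+O(\varrho^{-2})$. So there is an $\omega'$ of mass one, supported on pairs of diameter at most $r_1$, with $\|\omega-\omega'\|_{L^1}\le\ell^{-K'}$.

Apply Lemma \ref{le:FD} with precision $K'$ to $f_\nu=w_\nu-m_\nu\omega'$, and call the result $\phi_\nu$. Define
$$
\sigma=D_0+2\chi\Sym\la w,\phi^T\ra,\qquad U=-\sqrt\chi\sum_\nu\phi_\nu\circ\widetilde{\partial_\nu F}.
$$
The functions $\phi_\nu$ and $f_\nu+\cL\phi_\nu$ are supported in $\cN_{2R}$, and $|\mu|R^2\le M^{-1/2}$. By \eqref{near},
\begin{equation}\label{small}
\|f_\nu+\cL\phi_\nu\|_{-1}+\|\mu\phi_\nu\|_{-1}\le\ell^{C-K'}.
\end{equation}
Thus $\|\cR_\mu(w_\nu-m_\nu\omega)-\phi_\nu\|_1\le\ell^{C-K'}$. Pairing with $w$ gives \eqref{maina}.

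Now normalize $\|F\|_{1,*}=1$. The bounds \eqref{small} remain true after applying $\circ\,\widetilde{\partial_\nu F}$, for the same reason. We have $\eps R\le CM^{-1/2}$. So Lemma \ref{le:product}, \eqref{circ} and \eqref{Gbounds} give
$$
(\cL-\mu)U=\sqrt\chi\sum_\nu w_\nu\circ\partial_\nu F+B_\omega F-E_{\sigma-D_0}F
$$
up to an error $\ell^{C-K'}$ in $\|\cdot\|_{-1}$. Adding Lemma \ref{le:smooth} proves \eqref{mainb}. \myendproof

\section{A Preliminary Lower Bound}

Recall \eqref{notation}. The energy identity gives $\Sigma\ge D_0$ and
\begin{equation}\label{energy}
2\chi\,\|\cR_\lambda^*(k\cdot w)\|_1^2\le k\cdot(\Sigma-D_0)k,\qquad k\in\R^2 .
\end{equation}
Since $m^\perp\cdot w$ has mass zero, \eqref{finite} shows that $\Sigma_\perp:=m^\perp\cdot\Sigma m^\perp\asymp1$. We have $\det\Sigma=s\Sigma_\perp$, and therefore
$$
s\asymp\|\Sigma\|\le C\ell,\qquad\gamma=4\chi\,s^{-3/2}\Sigma_\perp^{-1/2},\qquad k\cdot\Sigma k\le C(sk_\parallel^2+k_\perp^2).
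$$

In the setting of Theorem \ref{mainest}, let $\lambda\le\mu\le\varrho^{-2}M^{-2}$. Lemma \ref{le:smooth} gives $\|\omega\|_{-1,\mu}^2\le C|\log(\mu\varrho^2)|$. By \eqref{maina} and by \eqref{energy} at $\mu$,
\begin{equation}\label{apriori}
|k\cdot(\hat D(\mu)-\sigma)k|\le C|m\cdot k|\,\big(k\cdot\hat D(\mu)k\big)^{1/2}|\log(\mu\varrho^2)|^{1/2}+C\ell^{-K}|k|^2 .
\end{equation}

\begin{lemma}\label{le:lower}
There are arbitrarily large $\ell$ with $s\ge\ell^{0.66}$.
\end{lemma}

\myproof Suppose not. Put $\alpha=\ell^{0.66}$ and $\Delta=\ell^{0.55}$. For $2\le j\le\ell/(10\Delta)$, apply Theorem \ref{mainest} with $\varrho_j=\lambda^{-1/2}M^{-j}$ and $Y=\varrho_j\,{\rm Id}$, obtaining $\omega_j$ and $\sigma_j$. By \eqref{apriori} with $\mu=\varrho_j^{-2}M^{-2}$,
$$
|k\cdot\sigma_jk|\le C(\alpha k_\parallel^2+k_\perp^2).
$$
Let $F_j$ have degree two, with $\hat F_j(k,-k)=|k|^{-2}$ on
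$$
\big\{M^{-2}\le\varrho_j|k|<M^{-1},\ \ \sqrt\alpha\,|k_\parallel|\le|k_\perp|\big\}
$$
and zero elsewhere. These supports are disjoint. The function $\Phi=\sum_j(F_j+U_j)$ satisfies $\la m\cdot w,\Phi\ra\asymp\ell/\sqrt\alpha$. Also
$$
\Big\|\sum_j(\lambda+E_{\sigma_j})F_j\Big\|_{-1,*}^2\le\frac{C\ell}{\sqrt\alpha},\qquad\Big\|\sum_jB_{\omega_j}F_j\Big\|_{-1,*}^2\le\frac{C\Delta\ell}{\alpha^{3/2}}.
$$
For the second bound, treat the three terms of $B_{\omega_j}F_j$ separately. For each of them different $j$ have disjoint supports, and the integral over the relative momentum of the new pair is $O(\Delta)$.

By \eqref{mainb} and Lemma \ref{le:smooth}, $\|(\lambda-\cL)\Phi\|_{-1}^2\le C\ell/\sqrt\alpha$. Hence, by \eqref{energy},
$$
c\ell/\sqrt\alpha\le\la\cR_\lambda^*(m\cdot w),(\lambda-\cL)\Phi\ra\le C\sqrt s\,(\ell/\sqrt\alpha)^{1/2}.
$$
This gives $s\ge c\ell^{0.67}$, a contradiction. \myendproof

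\section{Expansion of the Resolvent}

\begin{lemma}\label{le:exp}
There are functions $d_k(\zeta,\Delta)$, independent of $p$, $\rho$ and $\lambda$, which are analytic in $\zeta$ and bounded by $C_k\Delta^k$ for $\re\zeta\ge1/2$, with the following property. If $s\ge\ell^{0.65}$, then for every $K$,
\begin{equation}\label{exp}
\hat D(\lambda\zeta)=\Sigma+s\,mm^T\sum_{k=1}^{3K+3}d_k(\zeta,\Delta)\gamma^k+O(\ell^{-K}),
\end{equation}
uniformly for $\Delta$ as in \eqref{Delta}, $\re\zeta\ge1/2$ and $|\zeta|\le M^{1/2}$.
\end{lemma}

\myproof Let $K'$ be much larger than $K$. Change variables to $q=\lambda^{-1/2}O\Sigma^{1/2}k$, where the rotation $O$ is chosen so that $m\cdot k=\sqrt{\lambda/s}\,q^{(1)}$. The superscript denotes the first coordinate. Put $\vartheta_j(q)=\vartheta(|q|/M^j)$.

For boundedly many $j\ge1$, apply Theorem \ref{mainest} with $\varrho_j=\lambda^{-1/2}M^{-j}$ and $\hat\omega_j=2\vartheta_j$, obtaining $\sigma_j$. Define symmetric matrices $\kappa_j$ by $k\cdot(\Sigma-\sigma_j)k=\lambda\,q\cdot\kappa_jq$. By \eqref{apriori} with $\mu=\lambda$ and by the assumption on $s$,
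\begin{equation}\label{kappa}
\|\kappa_j\|\le C\sqrt{\Delta/s}\le C\ell^{-1/40},\qquad\gamma\Delta\le C\ell^{-3/8}.
\end{equation}

In degree $n$ write $\hat F(k)=(\sqrt{\det\Sigma}/\lambda)^{(n-1)/2}F(q)$. This rescaling is unitary. In the new variables let $E=\frac12\sum|q_i|^2$ and $E_\kappa=\frac12\sum q_i\cdot\kappa q_i$. Then
$$
\lambda\zeta+E_{\sigma_j}-B_{\omega_j}+B^*=\lambda(\zeta+E-T_j),\qquad T_j=E_{\kappa_j}+\sqrt\gamma\,(a_j-a^*).
$$
With $\int_u$ denoting $\int du/4\pi^2$, the operators here are
\begin{align*}
a_jF&=-i\sum_{l<l'}\vartheta_j\Big(\frac{q_l-q_{l'}}2\Big)(q_l+q_{l'})^{(1)}F(q_l+q_{l'},\dots),\\
a^*F&=\frac i2\sum_lq_l^{(1)}\int_uF\Big(\dots,\frac{q_l}2+u,\frac{q_l}2-u,\dots\Big).
\end{align*}

The integral of $(1+|u|^2)^{-1}$ over $|u|\le M^C$ is $O(\Delta)$. Consider functions of bounded degree with all momenta at most $M^C$. By the Schwarz inequality, on such functions
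\begin{equation}\label{sector}
\|(1+E)^{-1/2}a_jF\|+\|(1+E)^{-1/2}a^*F\|\le C\sqrt\Delta\,\|(1+E)^{1/2}F\|.
\end{equation}
Put $\cG=(\zeta+E)^{-1}$ and note that $|\zeta+E|\ge(1+E)/2$. Starting in degree two, define
$$
F_{j,0}=\cG\vartheta_j,\qquad F_{j,i}=\cG\,T_{j+i}F_{j,i-1}.
$$
Then $F_{j,i}$ has momenta at most $CM^{j+i}$. By \eqref{kappa} and \eqref{sector},
$$
\|(1+E)^{1/2}F_{j,i}\|\le C\sqrt\Delta\,\ell^{-i/40}.
$$

Apply \eqref{mainb} to $F_{j,i}$ at the scale $\varrho_{j+i+1}$, and sum over $0\le i\le I$. The sum telescopes. Its normalization is
$$
\Phi=\frac2\lambda\Big(\frac\lambda{\sqrt{\det\Sigma}}\Big)^{1/2}\sum_{i=0}^I(F_{j,i}+U_{j,i}).
$$
The difference $(\lambda\zeta-\cL)\Phi-\omega_j$ consists of the errors in \eqref{mainb} and the term $T_{j+I+1}F_{j,I}$. We have $E_{D_0}\le\lambda E\le C\ell E_{D_0}$. So by Lemma \ref{le:smooth} the last term has norm at most $\ell^{C-I/40}$ in $\|\cdot\|_{-1}$.

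Take $I$ and the precision in Theorem \ref{mainest} large. Then $\la w,\cR_{\lambda\zeta}\omega_j\ra=\la w,\Phi\ra+O(\ell^{-K'})$. Only the degree two parts $F_{j,i}^{[2]}$ pair with $w$, and $\cos(k\cdot z)=1+O(\lambda^{0.8})$ on their supports. Hence \eqref{maina} becomes
\begin{equation}\label{closed}
\hat D(\lambda\zeta)=\sigma_j+s\gamma\,\cI_j(\zeta)\,mm^T+O(\ell^{-K'}),\qquad\cI_j(\zeta)=\sum_{i=0}^I\int_qF_{j,i}^{[2]}.
\end{equation}
At $\zeta=1$ this is a closed system for the unknown matrices:
\begin{equation}\label{system}
\kappa_j=\gamma\,\cI_j(1)\,e_1e_1^T+O(\ell^{-K'}).
\end{equation}

Odd powers of $\sqrt\gamma$ do not return to degree two. So $\cI_j$ is a polynomial in $\gamma$ and the entries of $\kappa_{j+1},\dots,\kappa_{j+I}$. Its coefficients depend only on $\zeta$ and $\Delta$. By \eqref{sector}, the coefficient of a monomial of degree $l$ in $\gamma$ is $O(\Delta^{l+1})$.

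Without its error term, and with $I=\infty$, the system \eqref{system} has a unique solution in formal power series of $\gamma$. The coefficient of $\gamma^k$ in this solution is $O(\Delta^k)$. In the region \eqref{kappa}, the right side of \eqref{system} is Lipschitz in the $\kappa$'s with constant $C\gamma\Delta\le\ell^{-1/3}$. Substitute \eqref{system} into itself $3K'$ times, which involves only boundedly many indices. This shows that the true $\kappa_j$ agree with a long truncation of the formal solution up to $O(\ell^{-K'})$.

Finally, \eqref{closed} gives
$$
\hat D(\lambda\zeta)-\Sigma=s\gamma\,[\cI_1(\zeta)-\cI_1(1)]\,mm^T+O(\ell^{-K'}).
$$
Let $\sum_kd_k\gamma^k$ be the formal series obtained by inserting the formal solution into $\gamma[\cI_1(\zeta)-\cI_1(1)]$. By \eqref{kappa}, the terms beyond $k=3K+3$ may be dropped. This proves \eqref{exp}. \myendproof

\subsection{The First Two Coefficients}

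Put $\beta_k(\Delta)=-\partial_\zeta d_k(1,\Delta)$. This is $O(\Delta^k)$ by Cauchy's estimate.

\begin{lemma}\label{le:beta}
As $\Delta\to\infty$, $\beta_1(\Delta)$ and $\beta_2(\Delta)$ converge to the values in Theorem \ref{th:flow}.
\end{lemma}

\myproof We have $\beta_1(\Delta)=\int_q\vartheta_1(q)(1+|q|^2)^{-2}$, which tends to $1/4\pi$.

The coefficient of $\gamma$ in $\cI_1$ comes from $\cG E_{\kappa_2}\cG\vartheta_1$ and from $-\gamma\,\cG a^*\cG a_2\cG\vartheta_1$. To leading order $\kappa_2=\gamma\,e_1e_1^T\int_u\vartheta_2(u)/(1+|u|^2)$. Writing out the three terms of $a_2$, we find that this coefficient is $X_1+X_2$, where
\begin{align*}
X_1&=\int_q\frac{(q^{(1)})^2\,\vartheta_1(q)}{(\zeta+|q|^2)^2}\int_u\vartheta_2(u)\Big[\frac1{1+|u|^2}-\frac1{\zeta+\frac34|q|^2+|u|^2}\Big],\\
X_2&=-2\int_q\int_u\frac{q^{(1)}u^{(1)}\,\vartheta_1(u)\,\vartheta_2(q+u/2)}{(\zeta+|q|^2)(\zeta+|u|^2)(\zeta+|q|^2+|u|^2+q\cdot u)}.
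\end{align*}
After differentiation in $\zeta$, dominated convergence removes the cutoffs. The inner integral in $X_1$ tends to $\frac1{4\pi}\log(\zeta+\frac34|q|^2)$. With $v=|q|^2$, the limit of $-32\pi^2X_1'(1)$ is
$$
\int_0^\infty v\Big[\frac{2\log(1+3v/4)}{(1+v)^3}-\frac1{(1+v)^2(1+3v/4)}\Big]dv=1-\log\frac43 .
$$
In $X_2$, write each denominator as a Laplace integral and evaluate the Gaussian integral in $q,u$. The limit of $-32\pi^2X_2'(1)$ is
$$
\int_{\R_+^3}\frac{(t_1+t_2+t_3)\,e^{-t_1-t_2-t_3}\;t_2\,dt}{[(t_1+t_2)(t_2+t_3)-t_2^2/4]^2}=\int_1^\infty\!\!\int_1^\infty\frac{dv\,dv'}{(vv'-1/4)^2}=4\log\frac43 .
$$
Adding the two limits gives $\beta_2$. \myendproof

\section{Conclusions}

\subsection{Proof of Theorem \ref{th:flow}}

Primes now denote $d/d\ell$. Whenever $s\ge\ell^{0.65}$, Cauchy's estimate applied to \eqref{exp} gives
\begin{equation}\label{ode}
\Sigma'=s\,mm^T\sum_{k\le3K+3}\beta_k(\Delta)\gamma^k+O(\ell^{-K}).
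\end{equation}
Since $s'=s^2(\Sigma^{-1}m)\cdot\Sigma'\,\Sigma^{-1}m$, it follows that
\begin{equation}\label{odes}
s'=s\sum_{k\le3K+3}\beta_k(\Delta)\gamma^k+O(\ell^{2-K}).
\end{equation}

Take $\Delta=\ell^{0.55}$, so that $\Delta^3\gamma^2\to0$. By Lemma \ref{le:beta}, $s'\asymp s\gamma\asymp s^{-1/2}$ whenever $\ell$ is large and $s\ge\ell^{0.65}$. On the curve $s=\ell^{0.65}$ this exceeds the slope of the curve. By Lemma \ref{le:lower}, $s$ therefore stays above the curve for all large $\ell$. Integration gives $s\asymp\ell^{2/3}$ and $\gamma\asymp1/\ell$.

By \eqref{ode} and \eqref{odes}, the derivative of $\Sigma-s\,mm^T$ is $O(\ell^{-K})$ for every $K$. So this matrix converges, faster than every power of $1/\ell$. It annihilates $\Sigma^{-1}m$, and its quadratic form at $m^\perp$ is $\Sigma_\perp\ge c$. Hence its limit has the form $bb^T$, and $\Sigma_\perp=(m^\perp\cdot b)^2+O(\ell^{-K})$.

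It remains to remove the dependence on $\Delta$. This follows because the left side of \eqref{odes} does not depend on $\Delta$.

\begin{lemma}\label{le:stab}
Let $X$ be a function of $\lambda$ alone. Suppose that for every $K$ there is $K_1\ge K$ such that $X=\sum_{k\le K_1}x_k(\Delta)\gamma^k+O(\ell^{-K})$, uniformly under \eqref{Delta}. Then each $x_k(\Delta)$ has a limit $x_k$, and $X=\sum_{k\le K}x_k\gamma^k+O(\ell^{-K-1})$ for every $K$.
\end{lemma}

\myproof Let $\Delta\le\tilde\Delta\le2\Delta$. Both numbers satisfy \eqref{Delta} for all $\ell\in[\Delta^{1.7},\Delta^{1.8}]$. On this range the continuous function $\gamma$ takes every value in $[\Delta^{-1.75},2\Delta^{-1.75}]$. Hence the polynomial $\sum_{k\le K_1}[x_k(\Delta)-x_k(\tilde\Delta)]\gamma^k$ is $O(\Delta^{-1.7K})$ on that interval. Its $k$th coefficient is therefore $O(\Delta^{1.75k-1.7K})$. Since $K$ is arbitrary, $x_k(\Delta)$ converges faster than every power of $1/\Delta$. \myendproof

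Apply the lemma to $X=s'/s$, and use Lemma \ref{le:beta}. This proves Theorem \ref{th:flow}.

\subsection{Proof of Theorem \ref{th:main}}

Put $y=1/\gamma$. By Theorem \ref{th:flow}, $y'=\frac32\sum_{k\le K}\beta_ky^{1-k}+O(\ell^{-K})$. Separation of variables gives an asymptotic expansion
$$
\frac32\beta_1\ell+{\rm const}\ \sim\ y-\frac{\beta_2}{\beta_1}\log y+\sum_{k\ge1}c_ky^{-k}
$$
with absolute constants $c_k$. Inverting it, we obtain
\begin{equation}\label{y}
y\ \sim\ \frac3{8\pi}\Big\{\ell+\Big(\frac13+\log\frac43\Big)\log\ell+\tilde c_0+\sum_{k\ge1}\frac{\tilde P_k(\log\ell)}{\ell^k}\Big\}.
\end{equation}
Here $\deg\tilde P_k\le k$, and $\tilde P_k$ depends only on $\tilde c_0$.

Take $\lambda=1/t$. Laplace inversion gives the absolutely convergent integral
$$
D(t)=\frac1{2\pi i}\int_{\re\zeta=1}e^\zeta\zeta^{-2}\hat D(\lambda\zeta)\,d\zeta .
$$
The part $|\zeta|>M^{1/2}$ is $O(\ell M^{-1/2})$. Insert \eqref{exp}, and let $x_k(\Delta)$ be the same integral with $d_k$ in place of $\hat D$. Put $X=m\cdot(D(t)-\Sigma)m/(s|m|^4)$. Then $D(t)=\Sigma+sX\,mm^T+O(\ell^{-K})$. By Lemma \ref{le:stab}, $X\sim\sum_{k\ge1}x_k\gamma^k$ with absolute constants $x_k$.

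Thus the first formula of the theorem holds with $h=s(1+X)$, and
$$
h^{3/2}=\frac{4\chi}{|m^\perp\cdot b|}\,y\,(1+X)^{3/2}+O(\ell^{-K}).
$$
The factor $(1+X)^{3/2}$ changes only the constant and the later terms of \eqref{y}. This proves the expansion.

Finally put $w_\perp=m^\perp\cdot w$. Then
$$
(m^\perp\cdot b)^2=m^\perp\cdot D_0m^\perp+2\chi\lim_{\lambda\to0}\la w_\perp,\cR_\lambda w_\perp\ra .
$$
The function $w_\perp$ vanishes exactly when the asymmetry is uniaxial. Otherwise the limit is positive, because by \eqref{finite} and \eqref{energy}
$$
\|w_\perp\|^2=\la\cR_\lambda^*w_\perp,(\lambda-\cL)w_\perp\ra\le C\la w_\perp,\cR_\lambda w_\perp\ra^{1/2}.
$$
This completes the proof. \myendproof

\subsection{Proof of Theorem \ref{th:tail}}

Let $N=\lfloor\ell^8\rfloor$. We first show that
\begin{equation}\label{sect}
|\la g,\cL_Nf\ra|\le\ell^C\|g\|_1\|f\|_1 .
\end{equation}
For $S$ this is clear, and for $A_+$ and $A_+^*$ it follows from Lemma \ref{le:trace}.

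For $A_0$ in degree $n$, extend $f$ and $g$ by zero to $(\Z^2)^n$. Let $\tau_i$ shift the $i$th variable by $z$. Then $\la g,A_0f\ra$ is a fixed linear combination, over $z$, of the pairings of $g$ with $\sum_i(\tau_i-1)f$, normalized by $1/n!$. Translation invariance means $\tau_1\cdots\tau_n=1$, so
$$
\sum_i(\tau_i-1)=\sum_i(1-\tau_1\cdots\tau_{i-1})(\tau_i-1).
$$
By \eqref{near}, $(\tau_i-1)f$ has normalized norm at most $\ell^C\|f\|_1$, and the same holds for $g$. This proves \eqref{sect}.

Thus the numerical range of $\lambda-\cL_N$ lies in the sector $|\operatorname{Im}\mu|\le\ell^C\re\mu$. Its semigroup is contractive in the dual sector of complex times. By Cauchy's estimate, for $1\le\lambda t\le2$ and $j\le3$,
$$
\|(\lambda-\cL_N)^je^{t\cL_N}\|\le\ell^C\lambda^j .
$$
Write $w=(\lambda-\cL_N)u=(\lambda-\cL_N^*)u^*$. The energy estimate gives $\|u\|^2+\|u^*\|^2\le C\ell/\lambda$. Hence the time derivative of $\la w,e^{t\cL_N}w^T\ra$ is $O(\ell^C\lambda^2)$ on this interval.

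By Lemma \ref{le:weight}, the component of degree $N$ of $e^{t\cL_N}w$ has norm $O(e^{-\ell^2})$ for $\lambda t\le2$. By Duhamel's formula, $\|e^{t\cL}w-e^{t\cL_N}w\|=O(\lambda^2)$. Taking $\lambda=1/t$, we conclude that
\begin{equation}\label{lip}
\|\cC(t+v)-\cC(t)\|\le\ell^C(1+v)\,t^{-2},\qquad0\le v\le t .
\end{equation}

Let $h_K$ be $h$ with the remainder in Theorem \ref{th:main} omitted, and put
$$
H(t)=t\,[D(t)-bb^T-h_K(t)\,mm^T].
$$
Then $H=O(t\ell^{-K})$. By \eqref{GK}, $d^2H/dt^2=2\chi\,\cC-mm^T\,d^2(th_K)/dt^2$, and this also satisfies \eqref{lip}. Compare it with the second difference quotient of $H$ at step $t\ell^{-K/3}$. We obtain $d^2H/dt^2=O(t^{-1}\ell^{C-K/3})$. Since $K$ is arbitrary, this is the first claim.

The second claim follows from
$$
\frac{d^2(th_K)}{dt^2}=\frac{\chi\,(1+O(1/\ell))}{\pi t\,|m^\perp\cdot b|\sqrt h}
$$
and $\det D(t)=(m^\perp\cdot b)^2h+O(\ell^{-K})$. \myendproof

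\end{document}
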